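\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thx}{Theorem}
\renewcommand{\thethx}{\Alph{thx}}
\theoremstyle{definition}
\newtheorem{qua}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}

\begin{document}
\parskip1ex
\title{Minimal surfaces at the almost Fuchsian threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\cong S\times\R$ be a complete hyperbolic three-manifold containing a closed incompressible minimal surface of genus $g$ with maximum principal curvature $\lambda_0$. When $\lambda_0\le1$ we prove an isoperimetric inequality with a universal constant. It shows that the limit set has Hausdorff dimension less than $1.9$ and that the convex core has volume less than $29(g-1)$. The threshold $1$ is sharp: in every genus there are closed fibered hyperbolic three-manifolds with embedded stable minimal fibers for which $\lambda_0$ is arbitrarily close to $1$. So the gap theorem of Breslin and of Huang and Lowe fails without a bound on the injectivity radius. For least area surfaces we prove that the gap holds with no such bound.
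\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating Questions}
Let $S$ be a closed oriented surface of genus $g\ge2$. Uhlenbeck \cite{Uhl83} found that a complete hyperbolic metric on $S\times\R$ can be written down explicitly from a closed incompressible minimal surface whose maximum principal curvature $\lambda_0$ is at most $1$. For $\lambda_0<1$, Huang and Wang \cite{HW13} bounded the Hausdorff dimension of the limit set by $1+\lambda_0^2$, and the volume of the convex core by a quantity that blows up as $\lambda_0\to1$.

Huang and Lowe \cite{HL} treated the whole range $\lambda_0\le1$. They proved that these manifolds are geometrically finite, with convex core volume at most some $V(g)$ and dimension at most some $2-\eta(g)$. Nguyen, Schlenker and Seppi \cite{NSS25} then proved that they are quasi-Fuchsian. The constants $V(g)$ and $\eta(g)$ come from a compactness argument in fixed genus.

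\begin{qua}\label{q1}
How do these bounds depend on the genus? Can the dimension approach $2$ as $g\to\infty$?
\end{qua}

A minimal fiber of a closed fibered hyperbolic three-manifold has $\lambda_0>1$. Breslin \cite{Bre11}, and Huang and Lowe \cite[Theorem C]{HL}, showed that an embedded one has $\lambda_0>1+\epsilon$, where $\epsilon$ depends on the genus and on a lower bound for the injectivity radius. Huang and Lowe ask what survives without the latter.

\begin{qua}\label{q2}
Is there a gap $\epsilon(g)>0$ that depends only on the genus?
\end{qua}

Farre and Vargas Pallete \cite{FVP} obtained a gap for \emph{least area} fibers along certain sequences of mapping tori with injectivity radius tending to zero.

\begin{qua}\label{q3}
Is there a gap $\epsilon(g)>0$ for all least area fibers of genus $g$?
\end{qua}

We answer all three questions.

\subsection{Notation and Terminology}
\begin{enumerate}
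\item $\mathcal M_g$ is the class of complete hyperbolic three-manifolds diffeomorphic to $S\times\R$. By a \emph{minimal surface in} $M\in\mathcal M_g$ we mean a minimal immersion $S\to M$ that is a homotopy equivalence. It has \emph{least area} if it minimizes area among Lipschitz maps in its homotopy class.
\item The principal curvatures of a minimal surface $\Sigma$ are $\pm\lambda$ with $\lambda\ge0$, and $\lambda_0=\max_\Sigma\lambda$.
\item $M\in\mathcal M_g$ is \emph{weakly almost Fuchsian} if it contains a minimal surface with $\lambda_0\le1$.
\item $\Lambda(M)$ is the limit set, $C(M)$ is the convex core, and $C_1(M)$ is the unit neighborhood of $C(M)$. We write $\dim$ for Hausdorff dimension. $M$ is \emph{geometrically finite} if $\Vol C_1(M)<\infty$.
\end{enumerate}

\subsection{Main results}
Our first theorem answers Question \ref{q1}.

\begin{thx}\label{A}
Let $M\in\mathcal M_g$ be weakly almost Fuchsian. Every compact Lipschitz domain $\Omega\subset M$ satisfies
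\[
\Vol\Omega\le\frac{\sqrt{21}}4\Area\partial\Omega .
\]
Consequently
\[
\dim\Lambda(M)\le1+\sqrt{17/21}<1.9,\qquad \Vol C(M)\le2\sqrt{21}\,\pi(g-1)<29(g-1).
\]
\end{thx}

Linear growth in $g$ is optimal, as the finite covers of a single non-Fuchsian example show. Next, the answer to Question \ref{q2} is no.

\begin{thx}\label{B}
For every $g\ge2$ and $\epsilon>0$ there is a closed hyperbolic three-manifold fibering over the circle whose fiber has genus $g$ and is isotopic to an embedded, strictly stable minimal surface with $\lambda_0<1+\epsilon$.
\end{thx}

It follows that $1$ is the exact threshold in Theorem \ref{A}, in the geometric finiteness theorem of \cite{HL}, and in the quasi-Fuchsian theorem of \cite{NSS25}. It also follows that the gap theorem needs both of its hypotheses.

\begin{cor}\label{corB}
For every $g\ge2$ and $\epsilon>0$, embedded strictly stable minimal surfaces with $\lambda_0<1+\epsilon$ occur in manifolds $M\in\mathcal M_g$ of each of the following kinds:
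\begin{enumerate}
\item doubly degenerate;
\item with an accidental parabolic;
\item quasi-Fuchsian, with $\dim\Lambda(M)>2-\epsilon$ and $\Vol C(M)>1/\epsilon$.
\end{enumerate}
If the genus is left free, the manifolds of Theorem \ref{B} can be chosen with arbitrarily large injectivity radius.
\end{cor}

A minimal surface with $\lambda_0\le1$ has least area \cite{Uhl83}. If we keep this property as a hypothesis, the results of \cite{HL} extend past the threshold.

\begin{thx}\label{C}
For every $g\ge2$ there are $\epsilon,\eta,V>0$ with the following property. If $M\in\mathcal M_g$ contains a least area surface with $\lambda_0\le1+\epsilon$, then $M$ is geometrically finite, $\Vol C_1(M)\le V$, and $\dim\Lambda(M)\le2-\eta$.
\end{thx}

A least area fiber lifts to a least area surface in the infinite cyclic cover, which is doubly degenerate. So the answer to Question \ref{q3} is yes.

\begin{cor}\label{corC}
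For every $g\ge2$ there is $\epsilon(g)>0$ such that every least area fiber of genus $g$ in a closed fibered hyperbolic three-manifold has $\lambda_0>1+\epsilon(g)$.
\end{cor}

\begin{rem}
A gap $\epsilon(g)$ for all embedded minimal fibers is attributed to \cite{HL} in \cite[\S5.2]{Ver26}. The final version of \cite{HL} assumes a bound on the injectivity radius, and records a mistake in the proof of an earlier version. The unrestricted statement is false by Theorem \ref{B}, and Corollary \ref{corC} is a correct substitute.
\end{rem}

\begin{rem}
We do not claim that the numerical constants in Theorem \ref{A} are best possible. The constants in Theorem \ref{C} are not effective, and we do not know whether $\epsilon(g)$ can be taken independent of $g$.
\end{rem}

\subsection{Outline of the paper}
Background is collected in \S2. In \S3 we prove a gradient estimate for $\lambda$ and use it to build a bounded vector field of divergence one, which gives Theorem \ref{A}. In \S4 we join totally geodesic pairs of pants by wide parabolic catenoids and prove Theorem \ref{B}. In \S5 we show that a pinching neck of a least area surface has its two ends far apart in $\HH$, and deduce Theorem \ref{C}.

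\section{Preliminaries}

\subsection{Kleinian Surface Groups}\label{ksg}
We use the following known facts.

\begin{enumerate}
\item If $\Area\partial\Omega\ge h\Vol\Omega$ for all compact domains in $M$, then the bottom of the spectrum of $M$ is at least $h^2/4$, by Cheeger's inequality. If $M$ is quasi-Fuchsian and $d=\dim\Lambda(M)$, the bottom of the spectrum equals $d(2-d)$ \cite{Sul87}.
\item If $M\in\mathcal M_g$ is quasi-Fuchsian, the boundary of the $r$-neighborhood of $C(M)$ has area tending to $8\pi(g-1)$ as $r\to0$. Also $\Vol C_1(M)-\Vol C(M)$ is bounded in terms of $g$ \cite{Thu79}.
\item For each $V$ there is $\eta>0$ such that $\Vol C_1(M)\le V$ implies $\dim\Lambda(M)\le2-\eta$ for $M\in\mathcal M_g$ \cite[Corollary A]{BC94}.
\item Call a path in $\HH$ \emph{$K$-straight} if its length is at most $K$ times the distance between its endpoints, plus $K$. For each $K$ there are $D$ and $R$ such that a path whose subpaths of length at most $D$ are all $K$-straight is within Hausdorff distance $R$ of the geodesic with the same endpoints \cite[Chapter 3]{CDP90}. This contains the Morse lemma, which we also use for rays.
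\end{enumerate}

If $\gamma$ is loxodromic with complex length $\mathcal L$ and $p$ is at distance $r$ from its axis, then
\begin{equation}\label{disp}
\sinh^2\frac{d(p,\gamma p)}2=\sinh^2\frac{\operatorname{Re}\mathcal L}2+\Big|\sinh\frac{\mathcal L}2\Big|^2\sinh^2r .
\end{equation}
If $\gamma$ is parabolic, $\sinh\frac12d(p,\gamma p)$ decays like $e^{-t}$ along geodesic rays to the fixed point. In both cases the sublevel sets of $d(p,\gamma p)$ are convex.

\subsection{Minimal Surfaces}
Write the metric of a minimal surface as $e^{2w}|dz|^2$. The second fundamental form is $A=\operatorname{Re}(\phi\,dz^2)$ with $\phi$ holomorphic, and the Gaussian curvature is $-1-\lambda^2$. Put
\[
\rho=\lambda^2=e^{-4w}|\phi|^2,\qquad \chi=\phi_z-4w_z\phi,\qquad Q=e^{-6w}|\chi|^2 .
\]
The Gauss equation is $4w_{z\bar z}=e^{2w}(1+\rho)$. Hence
\begin{equation}\label{basic}
\rho_z=e^{-4w}\chi\bar\phi,\qquad \chi_{\bar z}=-e^{2w}(1+\rho)\phi,
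\end{equation}
and therefore
\begin{equation}\label{simons}
|\nabla\rho|^2=4\rho Q,\qquad \Delta\rho=4Q-4\rho(1+\rho).
\end{equation}
Thus $Q$ is a smooth extension of $|\nabla\lambda|^2$ across the zeros of $\phi$, and $\Delta\log\rho=-4(1+\rho)$ away from them.

On any two-sided surface the linearization of the mean curvature is $L=-\Delta+2-|A|^2$. A closed minimal surface is \emph{strictly stable} if the first eigenvalue of $L$ is positive. This holds when $L\psi>0$ for some $\psi>0$. By the implicit function theorem, a strictly stable minimal surface persists under smooth small changes of the ambient metric.

If $\Sigma\subset M\in\mathcal M_g$ has $\lambda_0\le1$, the normal exponential map identifies $M$ with $\Sigma\times\R$, and the metric is
\begin{equation}\label{normal}
dr^2+\big|(\cosh r\,\mathrm I+\sinh r\,A)\,\cdot\,\big|_\Sigma^2
\end{equation}
\cite[Theorem 3.3]{Uhl83}. Moreover $M$ is quasi-Fuchsian \cite{NSS25}.

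\section{Weakly Almost Fuchsian Manifolds are Uniformly Isoperimetric}

In the coordinates \eqref{normal}, the radial flow does not expand volume above points where $\lambda=1$. We make up for this by moving flux sideways along $-\nabla\rho$. The cost is controlled by the following estimate, which is in the spirit of Modica's gradient bound \cite{Mod85}.

\begin{lem}\label{grad}
On a closed minimal surface with $\lambda_0\le1$ we have $Q\le5(1-\rho)$.
\end{lem}

\begin{proof}
We first compute $\Delta\log Q$ where $Q>0$. By \eqref{basic} and $\phi_z=\chi+4w_z\phi$,
\[
\partial_z\frac{\chi_{\bar z}}{\chi}=-e^{2w}\Big[1+2\rho-(1+\rho)\frac\phi\chi\Big(\frac{\chi_z}\chi-6w_z\Big)\Big],
\]
\[
\frac{\chi_z}\chi-6w_z=\partial_z\log Q+e^{2w}(1+\rho)\frac{\bar\phi}{\bar\chi}.
\]
Also $e^{2w}|\phi/\chi|^2=\rho/Q$, and $\langle\nabla\rho,\nabla u\rangle=4Q\operatorname{Re}(u_z\phi/\chi)$ for real functions $u$. Since $\log Q=-6w+2\operatorname{Re}\log\chi$, we obtain
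\begin{equation}\label{boch}
\Delta\log Q=-14-22\rho+\frac{8\rho(1+\rho)^2}Q+\frac{2(1+\rho)}Q\langle\nabla\rho,\nabla\log Q\rangle .
\end{equation}

For $a>0$ put $b=1+a-\rho$, and suppose that the maximum $C$ of $Q/b$ is at least $5$. At a maximum point, $Q=Cb$, $\nabla\log Q=-\nabla\rho/b$, and
\[
\Delta\log Q+\frac{\Delta\rho}b+\frac{|\nabla\rho|^2}{b^2}\le0 .
\]
Substitute \eqref{simons} and \eqref{boch} and multiply by $b/2$. This gives
\[
\Big[2C-7-10\rho+5\rho^2+\frac{4\rho(1+\rho)^2}C\Big]+a(2C-7-11\rho)\le0 .
\]
The last term is at least $-8a$. The bracket increases with $C\ge5$, and at $C=5$ it equals $\frac15(4\rho^3+33\rho^2-46\rho+15)$. Since $4\rho^3\ge\frac{16}3\rho-\frac{64}{27}$ for $\rho\ge0$, this cubic is at least $33\rho^2-\frac{122}3\rho+\frac{341}{27}$, whose discriminant is $-\frac{120}9$. So the bracket is bounded below by a positive absolute constant, a contradiction for small $a$. Letting $a\to0$ proves the lemma.
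\end{proof}

\noindent\textit{Proof of Theorem \ref{A}:}
On $M=\Sigma\times\R$ put
\[
s=1-\rho,\qquad T=\tanh r,\qquad t=s\sinh^2r,\qquad J=1+t .
\]
By \eqref{normal} the volume form is $J\,dA\,dr$. With $\nabla$ and $\Delta$ taken on $\Sigma$, define
\[
X=\frac1J\Big(\beta\,\partial_r+\frac{T^2}8\nabla s\Big),\qquad \beta=\int_0^rJ\,dr-\frac{r-T}8\,\Delta s .
\]
Because $(r-T)'=T^2$, we have $J\dv X=\partial_r\beta+\frac{T^2}8\Delta s=J$. Thus $\dv X=1$. We will show that $|X|^2\le21/16$. By symmetry we may assume $r\ge0$.

The metric \eqref{normal} stretches vectors tangent to $\Sigma$ by a factor of at most $2\cosh r$. By Lemma \ref{grad}, $|\nabla s|_\Sigma^2=4\rho Q\le20s$. So the tangential part of $X$ has squared norm at most
\[
\frac{T^4}{64}\cdot\frac{80\,s\cosh^2r}{J^2}=\frac54\cdot\frac{T^2t}{(1+t)^2}\le\frac5{16}.
\]

For the radial part, \eqref{simons} gives $\frac18\Delta s=1-\frac12\big(s(2+\rho)+Q\big)$, and hence
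\[
\beta=T\Big(1+\frac t2\Big)+\frac{r-T}2\big(s(1+\rho)+Q\big)\ge0 .
\]
Using $s(1+\rho)+Q\le7s$ and $1-T\ge s(1-T)$, we find
\[
J-\beta\ge\frac s2\,G(r),\qquad G(r)=\frac{2-T}{1-T^2}+6T-7r .
\]
Now $(1-T^2)G'(r)=6T^4-6T^2+4T-2$. This polynomial is increasing on $[0,1]$ and changes sign between $T=0.82$ and $T=0.83$. At the minimum of $G$ we therefore have $r<1.2$ and $G>3.5+4.92-8.4>0$. So $0\le\beta\le J$, and $|X|^2\le1+\frac5{16}$.

The divergence theorem now gives the isoperimetric inequality. By \S\ref{ksg}(1), $d=\dim\Lambda(M)$ satisfies $d(2-d)\ge4/21$, which is the dimension bound. The volume bound follows by applying the inequality to small neighborhoods of $C(M)$ and using \S\ref{ksg}(2). \qed

\section{Minimal Fibers Have No Curvature Gap}

We construct the surface in a cusped manifold and then perform Dehn filling. The cusped manifolds, and the tubing of their pairs of pants, are taken from Agol \cite{Ago03}. Non-minimal surfaces with principal curvatures in $[-1,1]$ and accidental parabolics were built by Rubinstein \cite{Rub05}. Our task is to make the tubes so wide that the surface can be perturbed to a minimal one.

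We use the following result \cite[\S2]{Ago03}. Take a closed path in the pants graph of $S$ such that no curve belongs to all of its vertices. For each move, remove the newly introduced curve from the corresponding level of $S\times S^1$. The complement of the resulting link has a complete hyperbolic metric of finite volume. The pairs of pants occurring along the path are totally geodesic thrice-punctured spheres, and they cut the manifold into blocks, one for each move. There are only two isometry types of block, made from one or two regular ideal octahedra. A block has a rank one cusp for each of the two curves exchanged by the move, and for each boundary component of the subsurface supporting the move.

\begin{pro}\label{cusped}
Fix $g\ge2$. For all large $n$ there is a link complement $N_n\subset S\times S^1$ as above containing a closed, embedded, strictly stable minimal surface $\Sigma_n$ with $\lambda_0\le1+Cn^{-2}$. The surface is obtained, up to isotopy, by pushing a level surface up or down off the link components that lie on it. These components form a pants decomposition.
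\end{pro}

\begin{proof}
Below, $c$ and $C$ denote positive constants independent of $n$.

\emph{Step 1: wide cusps.} Fix a pants decomposition $P=\{c_1,\dots,c_{3g-3}\}$, and for each $j$ an elementary move replacing $c_j$ by a curve $c_j'$. Starting at $P$, perform $c_1\to c_1'\to c_1$ a total of $n$ times, then do the same with $c_2$, and so on through $c_{3g-3}$. Let $N_n$ be the manifold associated to this closed path. Let $F\subset N_n$ be the union of the totally geodesic pants of the initial vertex $P$.

In each block choose disjoint cusp neighborhoods bounded by flat annuli of one fixed small circumference. They fit together to form disjoint cusp neighborhoods in $N_n$. The surface $F$ meets $3g-3$ of these, one for each $c_j$, and it cuts each of their boundary tori into two flat annuli, of widths $W\ge W'$ say. Both annuli are unions of annuli coming from blocks, so $W'\ge c$ and $W\le Cn$.

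The curve $c_j$ shares a pair of pants with some $c_i$, $i\ne j$. The copy of $c_j$ present at the initial vertex survives all $2n$ moves on $c_i$ and $c_i'$, and each of these moves adds an annulus to its torus. Therefore
\begin{equation}\label{widths}
cn\le W\le Cn,\qquad W'\ge c .
\end{equation}
Lift the cusp to $\{z\ge1\}$ in the upper half-space with coordinates $(x,y,z)$, so that $c_j$ translates in the $x$-direction. The two ends of $F$ lift to the walls $y=0$ and $y=W$ and to their translates by multiples of $W+W'$.

\emph{Step 2: an approximate solution.} Put
\[
p(\zeta)=\int_0^\zeta\frac{\tau^2\,d\tau}{\sqrt{1-\tau^4}},\qquad R=\frac W{2p(1)} .
\]
The graphs $y=Rp(z/R)$ and $y=W-Rp(z/R)$, for $0<z\le R$, together form the parabolic catenoid of \cite{dCD83}. If $\theta$ is the angle between its profile curve and the horizontal, then $\cos\theta=(z/R)^2$, which is the first integral of the minimal surface equation. The principal curvature in the $x$-direction has absolute value $\cos\theta$. Thus
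\[
\lambda=(z/R)^2\le1,\qquad|\nabla\lambda|^2=4\lambda^2(1-\lambda^2).
\]
By \eqref{simons}, $\Delta\lambda=2\lambda-6\lambda^3$. So on the catenoid
\begin{equation}\label{super}
L(1+\lambda)=2-2\lambda^2+4\lambda^3\ge1 .
\end{equation}

Fix a cutoff function $\kappa(z)$ with values in $[0,1]$, equal to $0$ for $z\le2$ and to $1$ for $z\ge3$. In each cusp that meets $F$, replace the two walls by
\[
y=\kappa(z)Rp(z/R),\qquad y=W-\kappa(z)Rp(z/R),\qquad 1\le z\le R .
\]
This gives a closed embedded surface $\Sigma^0$ in the isotopy class described in the statement. For $1\le z\le3$, the function $Rp(z/R)$ and each of its derivatives are $O(n^{-2})$. Hence, for large $n$, the principal curvatures of $\Sigma^0$ lie in $[-1,1]$, and its mean curvature is $O(n^{-2})$ together with its derivatives.

Let $\psi=1+\kappa(z)(z/R)^2$ in the cusps and $\psi=1$ elsewhere. Off the catenoids $L\psi=2+O(n^{-2})$. Together with \eqref{super}, this shows that
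\[
1\le\psi\le2,\qquad L\psi\ge1\quad\text{on }\Sigma^0 .
\]

\emph{Step 3: perturbation.} Measure H\"older norms on unit balls in the universal cover of $\Sigma^0$. This cover is negatively curved, and its second fundamental form is bounded with all derivatives, uniformly in $n$. So the Schauder estimates hold with uniform constants.

Evaluating $Lu$ at a maximum of $|u|/\psi$ gives $\|u\|_\infty\le2\|Lu\|_\infty$. Hence $L$ is invertible and $\|u\|_{2,\alpha}\le C\|Lu\|_{0,\alpha}$. The mean curvature of the normal graph of $u$ is $H_0+Lu+E(u)$, where $\|H_0\|_{0,\alpha}\le Cn^{-2}$, $E(0)=0$, and for small $u,v$
\[
\|E(u)-E(v)\|_{0,\alpha}\le C\big(\|u\|_{2,\alpha}+\|v\|_{2,\alpha}\big)\|u-v\|_{2,\alpha}.
\]
For large $n$, the map $u\mapsto-L^{-1}(H_0+E(u))$ is therefore a contraction of a ball of radius $Cn^{-2}$ in $C^{2,\alpha}$. The graph $\Sigma_n$ of its fixed point is minimal and has $\lambda_0\le1+Cn^{-2}$. The coefficients of its Jacobi operator differ from those of $L$ by $O(n^{-2})$, and $\psi$ is bounded in $C^2$. So that operator is still positive on $\psi$, and $\Sigma_n$ is strictly stable.

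It remains to check that $\Sigma_n$ is embedded. Outside the cusps, $F$ has a tubular neighborhood of uniform width, because there are only two types of block. The same is true of a single lift of $\Sigma^0$ in a cusp, since all parabolic catenoids are congruent. Distinct lifts in a cusp lie below height $R$, in slabs separated by Euclidean distance at least $W'$. By \eqref{widths} they are at hyperbolic distance at least $c/n$. So $\Sigma^0$ has an embedded tubular neighborhood of width $c/n$, and for large $n$ the graph $\Sigma_n$ lies inside it.
\end{proof}

\noindent\textit{Proof of Theorem \ref{B}:}
Fix $n$ with $\lambda_0(\Sigma_n)<1+\epsilon$. Perform $1/m$ Dehn filling on every cusp of $N_n$, using the framing given by the level surfaces. Filling a level curve in this way amounts to cutting along the level and regluing by the $m$-th power of a Dehn twist. So the result is a closed mapping torus, and $\Sigma_n$ is a fiber.

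By Thurston's Dehn surgery theorem \cite{Thu79}, the filled manifolds are hyperbolic for large $m$, and their metrics converge smoothly to that of $N_n$ on compact sets. Since $\Sigma_n$ is strictly stable, for large $m$ it can be perturbed to an embedded, strictly stable minimal surface in the filled manifold, still with $\lambda_0<1+\epsilon$. \qed

\noindent\textit{Proof of Corollary \ref{corB}:}
For (1), take the infinite cyclic cover of a manifold from Theorem \ref{B}. For (2), take the cover of $N_n$ associated to $\pi_1(\Sigma_n)$. It belongs to $\mathcal M_g$ by \cite{Bon86}, and the curves $c_j$ are parabolic in it.

For (3), the manifold in (1) is an algebraic and geometric limit of quasi-Fuchsian manifolds \cite[Chapter 3]{McM96}, and the minimal surface persists in them. Their dimensions tend to $2$, by lower semicontinuity under algebraic convergence \cite{BJ97}. Their convex core volumes then tend to infinity by \S\ref{ksg}(2),(3).

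Finally, by residual finiteness, a manifold from Theorem \ref{B} has finite covers of arbitrarily large injectivity radius. Each component of the preimage of the minimal fiber is a strictly stable minimal fiber with the same $\lambda_0$. \qed

\section{Least Area Surfaces Beyond the Threshold}

In \S4 we used the wider of two annuli, although the narrower one saves more area. A least area surface has no such freedom, and this is the source of Theorem \ref{C}. Area comparisons in cusps and Margulis tubes appear in \cite{Has15,HW19,FVP}. As in \cite{HL}, we pass to cusped limits and straighten curves in the manner of McMullen \cite{McM99} and Taylor \cite{Tay97}. Here the normal exponential map need not be injective, and Proposition \ref{wide} takes its place.

We begin with the limit surfaces. In the next lemma, the exclusion of horocycles follows the argument of \cite{NSS25} for closed surfaces, and the convexity of $\cosh d$ goes back to Epstein \cite{Eps84}.

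\begin{lem}\label{qi}
Let $F$ be a complete connected oriented surface of finite area. Let $f:\tilde F\to\HH$ be an isometric minimal immersion whose second fundamental form descends to $F$ and satisfies $\lambda\le1$. Then $\lambda\to0$ at infinity in $F$, and there is $K_0\ge1$ such that
\[
d(x,y)\le K_0\,d(f(x),f(y))+K_0\qquad\text{for all }x,y\in\tilde F .
\]
\end{lem}

\begin{proof}
The curvature of $F$ lies in $[-2,-1]$. So $F$ is conformally a closed surface with finitely many punctures \cite{Hub57}, and its metric is bi-Lipschitz to the conformal hyperbolic metric \cite{Yau78}. The differential $\phi\,dz^2$ has bounded hyperbolic norm, so it has at most simple poles. Hence $\lambda\to0$ at the punctures.

Let $\sigma$ be a unit speed geodesic in $\tilde F$. The curvature of $f\circ\sigma$ is $k=|A(\sigma',\sigma')|\le1$. Suppose that $k\equiv1$ on a segment. This segment is a line of curvature along which $\lambda$ attains its maximum. Choose a local coordinate $z=x+iy$ in which $\phi=\pm1$ and the segment lies on $y=0$. Then $v=-\log\lambda$ solves $v_{xx}+v_{yy}=4\cosh v$, with $v=v_y=0$ on the segment.

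By uniqueness for the analytic Cauchy problem, $v$ depends only on $y$, and $v_y^2=8\sinh v$. Equivalently, $|\nabla\rho|^2=16\rho^2(1-\rho)$. By analyticity this identity holds on all of $F$. Then $|\nabla\log\rho|\le4$, so $\rho$ has no zeros. Thus $\nabla\log\rho$ is a bounded vector field of divergence at most $-4$ on a complete surface of finite area. Integration against cutoff functions shows that this is impossible.

Since $k\le1/2$ outside a compact subset of $F$, compactness now gives $c>0$ with $\int(1-k)\ge c$ on every geodesic segment of length one. Put $\Phi(t)=\cosh d(f\sigma(0),f\sigma(t))$. The Hessian of $\cosh d$ is $\cosh d$ times the metric, and its gradient has norm $\sinh d$. Hence $\Phi''\ge(1-k)\Phi\ge0$. So $\omega=\Phi'/\Phi$ lies in $[0,1]$ for $t\ge0$, and $\omega'+\omega\ge1-k$. Integrating,
\[
d(f\sigma(0),f\sigma(t))\ge\log\Phi(t)\ge\int_0^t(1-k)-1\ge c\lfloor t\rfloor-1 .\qedhere
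\]
\end{proof}

For the rest of this section, $\Sigma_n$ is a least area surface in $M_n\in\mathcal M_g$ with $\lambda_0(\Sigma_n)\le1+1/n$, and $f_n:\tilde\Sigma_n\to\HH$ is its equivariant lift. We discard finitely many $n$ as needed. The curvature of $\Sigma_n$ lies in $[-4,-1]$, and its area is at most $4\pi(g-1)$.

Pass to a subsequence along which the lengths of the primitive closed geodesics of $\Sigma_n$ shorter than the Margulis constant converge. There are at most $3g-3$ of them. Call those with limit zero \emph{pinched}. Fix $\delta>0$ small compared with the Margulis constant and with the nonzero limits. Let $\ell(u)$ be the length of the curve at distance $u$ on one side of a pinched geodesic. Jacobi field comparison gives
\begin{equation}\label{jac}
\tanh u\le\ell'(u)/\ell(u)\le2 .
\end{equation}

The \emph{collar} of a pinched geodesic is the annulus bounded by the two such curves of length $\delta$. Its lifts are called \emph{strips}. Strips are convex, and by the Margulis lemma distinct strips are at distance at least $1$. Points not interior to a collar or a strip are called \emph{thick}. The thick part of $\Sigma_n$ has at most $2g-2$ components, with injectivity radius bounded below and diameter bounded above. If $\gamma_n$ generates the stabilizer of a strip $B_n$, then
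\begin{equation}\label{move}
d(f_nx,\gamma_nf_nx)\le\delta\ \text{ on }B_n,\qquad d(f_nx,\gamma_nf_nx)\ge\delta/2\ \text{ on }\partial B_n .
\end{equation}
The second inequality holds because $f_n(\partial B_n)$ has curvature at most $3$ and $\delta$ is small.

The bound on $\lambda$ and elliptic estimates control all derivatives of the second fundamental form. After passing to a further subsequence, $\Sigma_n$ based in each thick component converges smoothly to a surface $F$ as in Lemma \ref{qi}. Fix one constant $K_0$ for these finitely many limits, and let $H$ be a corresponding Morse constant. For any thick points $x_n\in\tilde\Sigma_n$ we may normalize $f_n(x_n)$ to stay bounded. A subsequence of $(\tilde\Sigma_n,x_n,f_n)$ then converges to one of these limits $(\tilde F,x,f)$.

Suppose in addition that $x_n\in\partial B_n$. Along a subsequence, $\gamma_n$ converges to an isometry $\gamma$, which also acts on $\tilde F$ as a nontrivial deck transformation. The perpendiculars $\alpha_n$ from $x_n$ to the core geodesic of $B_n$ converge to a ray $\alpha$. By \eqref{jac}, $\gamma$ moves $\alpha(t)$ by at most $2\delta e^{-t}$. So $\alpha$ exits a cusp of $F$, and $\gamma$ has zero translation length in $\HH$. Its orbits are unbounded by Lemma \ref{qi}. Therefore
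\begin{equation}\label{para}
\gamma\text{ is parabolic, and }f\circ\alpha\text{ is asymptotic to every geodesic ending at its fixed point.}
\end{equation}
Here asymptotic means that the distance tends to zero. Indeed, $f\circ\alpha$ is a quasi-geodesic in a horoball about the fixed point, so it stays at bounded distance from such a geodesic. Its curvature tends to zero. So any limit of its translates along that geodesic is a complete geodesic at bounded distance from it, and the two must coincide.

The next proposition is the only place where we use the least area hypothesis.

\begin{pro}\label{wide}
Along any subsequence, if $x_n,y_n\in\partial B_n$ and $d(x_n,y_n)\to\infty$, then $d(f_nx_n,f_ny_n)\to\infty$.
\end{pro}

\begin{proof}
Suppose that $d(f_nx_n,f_ny_n)$ stays bounded along a subsequence.

\emph{Case 1: $x_n$ and $y_n$ lie on opposite boundary lines.} Take limits based at $x_n$ and at $y_n$ with the same normalization of $\HH$. Let $\alpha_n$ and $\alpha_n'$ be the perpendiculars from these points to the core. The two limits share the parabolic $\gamma$, so by \eqref{para} the two limit rays are asymptotic in $\HH$. We can therefore fix $t,t'$ such that, for large $n$,
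\[
d\big(f_n\alpha_n(t),f_n\alpha_n'(t')\big)<\tfrac1{20},\qquad \ell_n,\ell_n'<\tfrac1{20}.
\]
Here $\ell_n,\ell_n'$ are the lengths of the equidistant curves in the collar through the projections of $\alpha_n(t)$ and $\alpha_n'(t')$. By \eqref{jac} these lengths are bounded below independently of $n$. Again by \eqref{jac}, the annulus between the two curves has area at least
\[
\tfrac12\big(\ell_n+\ell_n'-2\ell(0)\big)>\tfrac13(\ell_n+\ell_n')
\]
for large $n$, since the length $\ell(0)$ of the pinched geodesic tends to zero.

Parametrize the lifts of the two curves by $\R$ at constant speed, starting from $\alpha_n(t)$ and $\alpha_n'(t')$, so that $\gamma_n$ acts as translation by $1$. Corresponding points have images at distance at most $3/20$ in $\HH$. Join them by geodesics. By convexity of the distance function, the resulting $\gamma_n$-equivariant map of $\R\times[0,1]$ has area at most $\frac3{20}(\ell_n+\ell_n')$ per period.

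Identify the region between the two lifted curves equivariantly with $\R\times[0,1]$, extending the boundary parametrizations. Replace $f_n$ by the new map on this region, and equivariantly on its translates. The result is equivariant for the same representation, so it descends to a map homotopic to $\Sigma_n$. It has smaller area, a contradiction.

\emph{Case 2: $x_n$ and $y_n$ lie on the same boundary line.} After moving $y_n$ by at most $\delta$, we have $y_n=\gamma_n^{k_n}x_n$ with $|k_n|\to\infty$. If $\gamma_n$ is parabolic, then
\[
\sinh\tfrac12d(f_nx_n,f_ny_n)=|k_n|\sinh\tfrac12d(f_nx_n,\gamma_nf_nx_n),
\]
which tends to infinity by \eqref{move}. So we may assume that $\gamma_n$ is loxodromic. Its translation length tends to zero. Let $Z_n$ be the cylinder about its axis through $f_nx_n$, and let $r_n$ be its radius.

Two points of $Z_n$ that differ by a translation $\tau$ and a rotation $\theta\in[-\pi,\pi]$ are at a distance $d$ in $\HH$ given by
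\[
\cosh d-1=\cosh^2r_n\,(\cosh\tau-1)+\sinh^2r_n\,(1-\cos\theta).
\]
So their distance in the flat metric of $Z_n$ is bounded in terms of $d$. The torus $Z_n/\langle\gamma_n\rangle$ is $\R^2$ modulo the lattice generated by a meridian $m_n$ and a shortest vector $v_n$ representing $\gamma_n$. By \eqref{move}, $|v_n|$ is bounded above and below. By assumption, some vector $k_nv_n+j_nm_n$ is bounded. Since $|k_nv_n|\to\infty$, we have $j_n\ne0$ for large $n$. The lattice thus contains two independent bounded vectors, and the torus has bounded diameter.

By \eqref{disp} and \eqref{move}, the image of any point on the opposite boundary line is at distance $r_n+O(1)$ from the axis. Some $\langle\gamma_n\rangle$-translate of it is therefore at bounded distance from $f_nx_n$. This is excluded by Case 1.
\end{proof}

Let $\sigma$ be a geodesic segment in $\tilde\Sigma_n$ with thick endpoints. It meets each strip in a connected arc. Define a path $\hat\sigma$ in $\HH$ by starting from $f_n\circ\sigma$ and replacing the image of each such arc by the geodesic with the same endpoints. We call these geodesics \emph{chords}.

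\begin{pro}\label{straight}
Let $K_1=2H(1+K_0)+K_0+1$. For each $D$ and all large $n$, every subpath of length at most $D$ of every path $\hat\sigma$ is $K_1$-straight.
\end{pro}

\begin{proof}
Otherwise, along a subsequence, there are subpaths of $\hat\sigma_n$ from $p_n$ to $p_n'$ that have length at most $D$ and are not $K_1$-straight. None is contained in one chord. Each therefore consists of a possibly trivial end piece of a chord, a middle part from $f_n(u_n)$ to $f_n(u_n')$, and a possibly trivial initial piece of a chord. Here $u_n,u_n'$ are thick points of $\sigma_n$.

The middle part contains at most $D+1$ chords, each of length at most $D$. By Proposition \ref{wide}, $d(u_n,u_n')$ is bounded. Take a limit based at $u_n$. We obtain $f:\tilde F\to\HH$, a geodesic $\sigma$ in $\tilde F$ containing points $u,u'$, and points $p,p'\in\HH$.

We claim that $d(p,f(q))\le H$ for some point $q$ of $\sigma$ at or before $u$. If $p_n=f_n(u_n)$, take $q=u$. Otherwise $p_n$ lies on a chord which replaces an arc of $\sigma_n$ ending at $u_n$. If these arcs have bounded length, the claim follows from Lemma \ref{qi} and the Morse lemma.

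If their lengths tend to infinity, then so do the lengths of the chords, by Proposition \ref{wide}. By \eqref{move} and convexity, the chord and the image of the arc both lie in the set of points moved at most $\delta$ by $\gamma_n$. In the limit they become a geodesic ray and a quasi-geodesic ray from $f(u)$. By \eqref{para} both lie in one horoball, so both end at its center. The Morse lemma again gives the claim.

In the same way, $d(p',f(q'))\le H$ for some $q'$ at or after $u'$. The limit of the lengths of the subpaths is then at most
\begin{align*}
d(p,f(u))+d(u,u')+d(f(u'),p')&\le2H+d(q,q')\\
&\le2H+K_0\big(d(p,p')+2H\big)+K_0 .
\end{align*}
This is less than $K_1d(p,p')+K_1$, a contradiction.
\end{proof}

\noindent\textit{Proof of Theorem \ref{C}:}
By \S\ref{ksg}(3) it suffices to find $\epsilon$ and $V$. If they do not exist, there is a sequence as above with $\Vol C_1(M_n)\ge n$, where the volume may be infinite.

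By Proposition \ref{straight} and \S\ref{ksg}(4), for large $n$ every geodesic of $\HH$ joining the images of two thick points is uniformly close to the corresponding path $\hat\sigma$. Every geodesic with endpoints in $\Lambda(M_n)$ is a limit of such segments. The convex hull of $\Lambda(M_n)$ lies within a universal distance of the union of these geodesics. So $C_1(M_n)$ lies within a uniform distance of the union of the thick part of $\Sigma_n$ and the projections of the chords.

The thick part has boundedly many components of bounded diameter, so its neighborhood has bounded volume. It remains to treat the chords of one strip $B_n$ for each of the at most $3g-3$ collars. Choose a point on each boundary line of $B_n$. Let $I_1,I_2$ be the perpendiculars from their images to the axis of $\gamma_n$, or the rays to its fixed point if $\gamma_n$ is parabolic. The endpoints of every chord are within $\delta$ of the $\langle\gamma_n\rangle$-orbits of the two chosen images. The axis, if there is one, is within $\delta$ of the orbit of $I_1$. Since triangles and quadrilaterals in $\HH$ are thin, every chord is uniformly close to $\langle\gamma_n\rangle(I_1\cup I_2)$. It thus suffices to bound, for fixed $R$, the volume of the image in $\HH/\langle\gamma_n\rangle$ of the $R$-neighborhood of $I=I_1$ or $I_2$.

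Put $E(p)=\sinh\frac12d(p,\gamma_np)$. This function decreases along $I$ from a value at most $\sinh(\delta/2)$. In the loxodromic case, \eqref{disp} gives
\[
|\sinh(\mathcal L/2)|\sinh r\le E\le|\sinh(\mathcal L/2)|\cosh r .
\]
In the parabolic case $E$ decays like $e^{-t}$. In both cases $\int_IE\le\sinh(\delta/2)$. So the points $p_j\in I$ at integer distances from its start satisfy $\sum_jE(p_j)\le2\sinh(\delta/2)$.

The balls $B(p_j,R+1)$ cover the $R$-neighborhood of $I$. Each point of $B(p_j,R+1)$ has at least $1/d(p_j,\gamma_np_j)$ translates under $\langle\gamma_n\rangle$ in $B(p_j,R+2)$. The image of $B(p_j,R+1)$ in the quotient therefore has volume at most $2E(p_j)\Vol B(p_j,R+2)$. Summing over $j$ gives a bound independent of $n$. Hence $\Vol C_1(M_n)$ is bounded along our subsequence, a contradiction. \qed

\begin{thebibliography}{McM99}

\bibitem[Ago03]{Ago03} I. Agol, \emph{Small 3-manifolds of large genus}, Geom. Dedicata \textbf{102} (2003); arXiv:math/0205091.

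\bibitem[BJ97]{BJ97} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997).

\bibitem[Bon86]{Bon86} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. \textbf{124} (1986).

\bibitem[Bre11]{Bre11} W. Breslin, \emph{Principal curvatures of fibers and Heegaard surfaces}, Pacific J. Math. \textbf{250} (2011).

\bibitem[BC94]{BC94} M. Burger and R. Canary, \emph{A lower bound on $\lambda_0$ for geometrically finite hyperbolic $n$-manifolds}, J. Reine Angew. Math. \textbf{454} (1994).

\bibitem[CDP90]{CDP90} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[dCD83]{dCD83} M. do Carmo and M. Dajczer, \emph{Rotation hypersurfaces in spaces of constant curvature}, Trans. Amer. Math. Soc. \textbf{277} (1983).

\bibitem[Eps84]{Eps84} C. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint, 1984.

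\bibitem[FVP]{FVP} J. Farre and F. Vargas Pallete, \emph{Minimal area surfaces and fibered hyperbolic 3-manifolds}, arXiv:2105.02631.

\bibitem[Has15]{Has15} J. Hass, \emph{Minimal fibrations of hyperbolic 3-manifolds}, arXiv:1512.04145.

\bibitem[HL]{HL} Z. Huang and B. Lowe, \emph{Beyond almost Fuchsian space}, arXiv:2104.11284.

\bibitem[HW13]{HW13} Z. Huang and B. Wang, \emph{On almost-Fuchsian manifolds}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem[HW19]{HW19} Z. Huang and B. Wang, \emph{Complex length of short curves and minimal fibrations of hyperbolic three-manifolds fibering over the circle}, Proc. Lond. Math. Soc. \textbf{118} (2019).

\bibitem[Hub57]{Hub57} A. Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. \textbf{32} (1957).

\bibitem[McM96]{McM96} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, Princeton, 1996.

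\bibitem[McM99]{McM99} C. McMullen, \emph{Hausdorff dimension and conformal dynamics I: strong convergence of Kleinian groups}, J. Differential Geom. \textbf{51} (1999).

\bibitem[Mod85]{Mod85} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem[NSS25]{NSS25} M.-T. Nguyen, J.-M. Schlenker and A. Seppi, \emph{Weakly almost-Fuchsian manifolds are nearly-Fuchsian}, arXiv:2501.12277.

\bibitem[Rub05]{Rub05} J. H. Rubinstein, \emph{Minimal surfaces in geometric 3-manifolds}, in Global theory of minimal surfaces, Clay Math. Proc. 2, 2005.

\bibitem[Sul87]{Sul87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987).

\bibitem[Tay97]{Tay97} E. Taylor, \emph{Geometric finiteness and the convergence of Kleinian groups}, Comm. Anal. Geom. \textbf{5} (1997).

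\bibitem[Thu79]{Thu79} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Uhl83]{Uhl83} K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic 3-manifolds}, in Seminar on minimal submanifolds, Ann. of Math. Studies 103, Princeton, 1983.

\bibitem[Ver26]{Ver26} A. Verjovsky, \emph{Cannon--Thurston maps, harmonic maps, and minimal surfaces in fibered hyperbolic 3-manifolds}, arXiv:2609.35858.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. \textbf{100} (1978).

\end{thebibliography}
\end{document}
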